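\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{prop}{\bf Proposition}[section]
\newtheorem{thm}[prop]{\bf Theorem}
\newtheorem{lem}[prop]{\bf Lemma}
\newtheorem{cor}[prop]{\bf Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{ex}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Arf}{\operatorname{Arf}}
\newcommand{\wind}{\operatorname{wind}}

\title{On Birkhoff sections of Anosov flows on a non-orientable 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary~37D20. Secondary~57K30, 57R15}

\begin{document}

\begin{abstract}
We give a negative answer to Fried's question whether every transitive Anosov flow on a closed 3-manifold has a Birkhoff section of genus one.
We construct counterexamples on infinitely many closed non-orientable hyperbolic 3-manifolds.
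The obstruction is an Arf invariant which is preserved by almost equivalence.
We also prove that on a non-orientable manifold the genera of all orientable Birkhoff sections of a given flow have the same parity.
As a consequence, there are at least eight almost equivalence classes of transitive Anosov flows, while orientability distinguishes only five.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns transitive Anosov flows on closed 3-manifolds which need not be orientable.
Fried \cite{Fri} showed that every such flow is described by a pseudo-Anosov map on a surface of the following kind, and it is natural to ask how simple the surface can be.

\begin{defi}[\cite{Fri}]
A {\em Birkhoff section} of a flow is a compact connected immersed surface $S$ whose interior is embedded and transverse to the flow, whose boundary circles cover periodic orbits, and which meets every orbit segment of some fixed length.
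We write $\widehat S$ for the closed surface obtained by collapsing each boundary circle to a point.
\end{defi}
\begin{defi}[see \cite{DS}]
Two flows are {\em almost equivalent} if, after finitely many periodic orbits are deleted from each, there is a homeomorphism between the complements which sends oriented orbits to oriented orbits.
\end{defi}

In \cite{Fri}, Fried asked whether every transitive Anosov flow has a Birkhoff section of genus one.
He made no assumption on the orientability of the foliations; see \cite[\S 1.4]{Ts1} for the history.
The related problem of classifying Anosov flows up to almost equivalence goes back to Christy \cite[Problem 3.54]{Kir} and Ghys.

Most work on these problems treats flows whose stable and unstable bundles are both orientable, and the results are affirmative.
Genus one sections exist for geodesic flows on hyperbolic surfaces \cite{Fri} and on many orbifolds \cite{Deh}.
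Minakawa showed that all suspensions of positive trace are almost equivalent, see \cite{DS}.
Tsang found genus one sections for flows with a return map of Penner type and for totally periodic flows \cite{Ts1}, and then for all such transitive flows on graph manifolds \cite{Ts2}.
See also Barthelm\'e, Salmoiraghi and Tsang \cite{BST}, who allow a further operation besides surgery.
As far as we know, no obstruction to a genus one section has been found.
The following theorem answers Fried's question (see \S\ref{sec.examples} for a proof).

\begin{thm}\label{thm.main}
There are infinitely many closed hyperbolic $3$-manifolds which carry a transitive Anosov flow all of whose Birkhoff sections $S$ satisfy $\chi(\widehat S)<0$.
These flows are not almost equivalent to the suspension of any hyperbolic automorphism of the torus.
\end{thm}

Our manifolds are non-orientable, and we prove nothing about the conjecture for flows with both bundles orientable \cite[Conjecture 1.1]{Ts1}.
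In our examples exactly one of the two bundles is orientable.
The same is true for the suspension of a hyperbolic matrix of determinant $-1$, so orientability alone does not explain Theorem \ref{thm.main}.
The explanation is a spin structure, determined by the flow, on the surface dual to the first Stiefel--Whitney class.

\begin{thm}\label{thm.arf}
Let $\phi$ be a transitive Anosov flow on a closed non-orientable $3$-manifold, with orientable stable or unstable bundle.
There is an invariant $\Arf(\phi)\in\Z/2$ of the almost equivalence class of $\phi$ with the following property:
if $\phi$ has a Birkhoff section $S$ with $\chi(\widehat S)\geq 0$, then $\Arf(\phi)=1$.
\end{thm}

The invariant is the class of a $\mathrm{Pin}^+$ structure in the bordism group $\Omega_3^{\mathrm{Pin}^+}\cong\Z/2$ of Kirby and Taylor \cite{KT}.
A second invariant is defined without any hypothesis on the bundles.

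\begin{thm}\label{thm.parity}
Let $\phi$ be a transitive Anosov flow on a closed non-orientable $3$-manifold.
There is an invariant $\kappa(\phi)\in\Z/2$ of the almost equivalence class of $\phi$ such that every orientable Birkhoff section of $\phi$ has genus congruent to $\kappa(\phi)+1$ modulo $2$.
\end{thm}

The {\em type} of an Anosov flow records which of the stable bundle, the unstable bundle and the manifold are orientable.
If two of them are orientable then so is the third, so there are five types.
Three of the types live on non-orientable manifolds.

\begin{cor}\label{cor.eight}
Each of the three types on non-orientable manifolds contains at least two almost equivalence classes of transitive Anosov flows.
In total there are at least eight classes.
\end{cor}

In \S\ref{sec.invariants} we define the invariants and prove Theorems \ref{thm.arf} and \ref{thm.parity}.
In \S\ref{sec.examples} we compute them for explicit volume preserving flows on graph manifolds, which are variants of the example of Bonatti and Langevin \cite{BL}.
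We then pass to hyperbolic manifolds by Goodman's surgery.

\section{Preliminaries}\label{sec.prelim}
Throughout, $\phi$ is a smooth Anosov flow on a closed connected 3-manifold $M$, generated by a vector field $X$, with splitting $TM=\R X\oplus E^s\oplus E^u$.
We put $L=\det TM$ and
$$w_1=w_1(L)=w_1(E^s)+w_1(E^u).$$

\subsection{Exteriors of periodic orbits}
The letter $C$ denotes a finite set of {\em orientation-preserving} periodic orbits, and $N(C)$ is the complement of thin open tubes around them.
For $\gamma\in C$, let $T_\gamma$ be the corresponding boundary torus and $\mu_\gamma$ its meridian.
The local weak stable leaf of $\gamma$ meets $T_\gamma$ in two curves if $E^s$ is orientable along $\gamma$, and in one curve otherwise.
We orient these curves by the flow.
We denote by $\lambda_\gamma\in H_1(T_\gamma;\Z)$ the class of one of them, and by $\delta_\gamma$ the class of their union.
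In the tube, $\delta_\gamma$ is homologous to $2\gamma$.

Suppose that $M$ is non-orientable. We say that $C$ is {\em large} if
\begin{itemize}
\item[(a)] the only classes in $H^1(M;\Z/2)$ which vanish on $C$ are $0$ and $w_1$, and
\item[(b)] the restriction of $w_1$ to $N(C)$ is the reduction of an integral class.
\end{itemize}
A set containing a large set is large.
We use the fact that the periodic orbits of a transitive Anosov flow generate the first homology \cite{Ada}.

\begin{lem}\label{lem.large}
If $\phi$ is transitive and $M$ is non-orientable, then a large set exists.
\end{lem}
\begin{proof}
The lift of $\phi$ to the orientation cover $\widetilde M$ has dense periodic orbits, so it is transitive.
Choose finitely many of its periodic orbits which generate $H_1(\widetilde M;\Z)$.
Each of them either projects homeomorphically to an orientation-preserving orbit, or doubly covers an orientation-reversing one.
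Let $C$ consist of the projections of the first kind.
A mod $2$ class vanishing on $C$ pulls back to zero on $\widetilde M$, which proves (a).

Let $\Z^w$ be the orientation local system.
The sequence $0\to\Z\to\Z[\Z/2]\to\Z^w\to0$ shows that $H_1(\widetilde M;\Z)\to H_1(M;\Z^w)$ is onto.
The generators of the second kind map to zero, because $H_1(S^1;\Z^w)=0$ on an orientation-reversing circle.
Hence $C$ generates $H_1(M;\Z^w)$.
By Poincar\'e duality, the restriction $H^2(M;\Z)\to H^2(N(C);\Z)$ is zero.
So the integral Bockstein of $w_1$ vanishes on $N(C)$, which proves (b).
\end{proof}

\subsection{Birkhoff sections}
Let $S$ be a Birkhoff section, co-oriented by the flow.
It defines an integral cohomology class on the complement of its boundary orbits, and this class is nonzero on each of their meridians.
The meridian of a Klein bottle has finite order in homology, so the boundary orbits are orientation-preserving.

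\begin{thm}[\cite{Fri}]\label{thm.fried}
Every transitive Anosov flow has a Birkhoff section.
Let $S$ be any Birkhoff section, and let $C$ be its set of boundary orbits.
Then $N(C)$ fibers over the circle with fiber $S\cap N(C)$.
The first return map induces a pseudo-Anosov map of $\widehat S$, whose invariant foliations are the traces of the weak foliations.
These are nonsingular on the interior of $S$, and a circle $c$ of $S\cap T_\gamma$ gives a point with $p(c)=|c\cdot\delta_\gamma|\geq1$ prongs.
\end{thm}

In particular, the Poincar\'e--Hopf formula gives
\begin{equation}\label{eq.prongs}
\chi(\widehat S)=\sum_c\Big(1-\frac{p(c)}2\Big).
\end{equation}
If $S$ is orientable and $M$ is not, then the monodromy of $N(C)$ reverses orientation.
In this case the class of $S$ in $H^1(N(C);\Z)$ reduces to $w_1$.

\subsection{Almost equivalence}
We need only the following topological consequence of almost equivalence.

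\begin{lem}\label{lem.ae}
Almost equivalent transitive Anosov flows $\phi$ and $\phi'$ have the same type.
If the manifolds are non-orientable, then there are large sets $C$, $C'$ and a diffeomorphism $N(C)\to N(C')$ which sends each $\lambda_\gamma$ and $\delta_\gamma$ to the corresponding $\lambda_{\gamma'}$ and $\delta_{\gamma'}$.
\end{lem}
\begin{proof}
Let $h:M\setminus D\to M'\setminus D'$ be an almost equivalence.
We are free to add any periodic orbit to $D$, and its image to $D'$.
The map $h$ matches the ends of the two manifolds, and hence matches each $\gamma\in D$ with some $\gamma'\in D'$.

The points of a punctured tube around $\gamma$ whose forward orbit stays in the tube form two annuli if $E^s$ is orientable along $\gamma$, and one annulus otherwise.
This number does not change when the tube shrinks, so it is preserved by $h$.
The same holds for $E^u$.
Since periodic orbits generate the first homology, the types agree.

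Let $\gamma\in D$ be orientation-preserving.
Consider orbit segments which cross a fixed tube around $\gamma$ and spend longer and longer times in it.
They do not cross the local stable and unstable leaves.
So, closed up by paths of bounded length, they have classes $k\lambda_\gamma+O(1)$ in the punctured tube, with $k\to+\infty$.
Their images have the same property at $\gamma'$.
Hence $h_*\lambda_\gamma=\lambda_{\gamma'}$, and by the previous paragraph $h_*\delta_\gamma=\delta_{\gamma'}$.

A homeomorphism of 3-manifolds can be approximated by diffeomorphisms \cite{Moi,Mun}.
A closed two-sided $\pi_1$-injective surface in a product end is isotopic to a level surface \cite{Wal,Hei}.
Therefore $h$ is properly homotopic to a diffeomorphism which restricts to a diffeomorphism of the compact exteriors of $D$ and $D'$.
Every diffeomorphism of a Klein bottle extends over the solid Klein bottle, see \cite{Lic}, so we may put the orientation-reversing orbits back.
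By Lemma \ref{lem.large}, we may have enlarged $D$ and $D'$ so that the remaining sets are large.
\end{proof}

\subsection{Spin surfaces}\label{ssec.spin}
We recall some facts from \cite{Joh,KT}.
A spin structure on a surface $F$ gives a function $q:H_1(F;\Z/2)\to\Z/2$ with $q(x+y)=q(x)+q(y)+x\cdot y$.
Changing the spin structure by a class in $H^1(F;\Z/2)$ adds that class to $q$.
If $F$ is closed, then $\Arf(F)=\sum q(x_i)q(y_i)$, where $x_i,y_i$ is a symplectic basis.
It is additive under disjoint union and invariant under spin cobordism.
On a torus, a form of Arf invariant $1$ is equal to $1$ on all three nonzero classes, and a form of Arf invariant $0$ is equal to $1$ on exactly one class.

If the spin structure comes from a nowhere zero vector field, then
\begin{equation}\label{eq.wind}
q(c)=\wind(c)+1 \pmod 2
\end{equation}
for every simple closed curve $c$, where $\wind(c)$ is the winding number of $c$ relative to the field.
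More generally, a two-sided surface $F$ in a parallelized 3-manifold inherits a spin structure.
Then $q(c)$ depends only on the isotopy class of $c$ as a knot framed by $F$.
It equals $1$ if the frame given by the tangent of $c$ and this framing is constant in the parallelization.

\section{Arf invariant and parity of the genus}\label{sec.invariants}
In this section $M$ is non-orientable.

\subsection{Arf invariant}
For a real line bundle $L$, the bundle $4L=L\otimes\R^4$ has structure group $\{\pm I\}\subset\mathrm{SO}(4)$.
The two lifts of $-I$ to $\mathrm{Spin}(4)=S^3\times S^3$ are $(1,-1)$ and $(-1,1)$, and both have order two.
The first lift defines a spin structure on $4L$, which we call {\em preferred}.
Wherever $L$ is trivial, it is the trivial spin structure.

A {\em $\mathrm{Pin}^+$ structure} $P$ on $M$ is a spin structure on $TM\oplus3L$.
Any two differ by a class in $H^1(M;\Z/2)$.
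Let $s$ be a section of $L$ which is transverse to the zero section, and let $\Sigma$ be its zero set.
Every closed embedded surface dual to $w_1$ arises in this way.
The derivative of $s$ identifies the normal bundle of $\Sigma$ with $L$, so that
$$(TM\oplus3L)|_\Sigma=T\Sigma\oplus4L.$$
Hence $P$ and the preferred spin structure on $4L$ determine a spin structure on $\Sigma$.

\begin{lem}[see also \cite{KT}]\label{lem.pin}
The number $\Arf(M,P):=\Arf(\Sigma)$ does not depend on $s$, and $\Arf(M,P+w_1)=\Arf(M,P)$.
\end{lem}
\begin{proof}
The zero set of a generic homotopy between two sections is a 3-manifold in $M\times[0,1]$.
The same construction makes it a spin cobordism, which proves the first assertion.

Replacing $s$ by $-s$ changes the identification above by a reflection in one summand of $4L$.
Conjugation by a reflection exchanges the two factors of $\mathrm{Spin}(4)$, and hence the two lifts of $-I$.
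So, up to reversing the orientation, $(P,-s)$ and $(P+w_1,s)$ induce the same spin structure on $\Sigma$.
The second assertion now follows from the first.
\end{proof}

\begin{defi}
Suppose that $E^s$ is orientable, and choose an orientation.
Then $E^u\cong L$ and $TM\oplus3L\cong\R^2\oplus4L$.
Let $P_\phi$ be the $\mathrm{Pin}^+$ structure given by the preferred spin structure on $4L$, and put $\Arf(\phi)=\Arf(M,P_\phi)$.
If $E^u$ is orientable, we exchange the roles of the two bundles.
\end{defi}

On an open set where $L$ is trivial, both bundles have nowhere zero sections $e_s$ and $e_u$, and $P_\phi$ is the spin structure of the parallelization $(X,e_s,e_u)$.
Thus \S\ref{ssec.spin} applies there.
In particular, on an orientable surface transverse to $X$, formula \eqref{eq.wind} holds for the projection of $e_s$ along $X$.

\begin{prop}\label{prop.filling}
Suppose that $E^s$ or $E^u$ is orientable, and let $C$ be large.
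Let $M'$ be obtained from $N=N(C)$ by attaching solid tori $W_\gamma$ whose meridians meet $\lambda_\gamma$ once, and let $\phi'$ be an Anosov flow on $M'$.
Assume that each $W_\gamma$ contains a periodic orbit $\gamma'$ of $\phi'$ such that
\begin{itemize}
\item the stable and unstable bundles of $\phi'$ are orientable along $\gamma'$, and
\item $\gamma'$, framed by its stable leaf, is isotopic in $W_\gamma$ to $\lambda_\gamma$, framed by $T_\gamma$.
\end{itemize}
Then the stable or unstable bundle of $\phi'$ is orientable, and $\Arf(\phi')=\Arf(\phi)$.
\end{prop}
\begin{proof}
A class in $H^1(N;\Z/2)$ which vanishes on $\partial N$ extends to a class on $M$ which vanishes on $C$.
By (a), it is $0$ or $w_1$.

The orbit $\gamma'$ generates $H_1(W_\gamma)$, so both bundles of $\phi'$ are orientable on $W_\gamma$.
Hence the first Stiefel--Whitney class of each is $0$ or $w_1$ on $N$.
Their sum is $w_1\neq0$, so one of them vanishes on $N$, and therefore on $M'$.

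Next we compare $P_\phi$ and $P_{\phi'}$ on $N$.
Each induces a quadratic form on $T_\gamma$.
Both forms have Arf invariant $0$, since each spin structure extends over a solid torus.
Both take the value $1$ on $\lambda_\gamma$, since along a periodic orbit framed by its stable leaf the frame is $(X,e_s,e_u)$ itself.
By \S\ref{ssec.spin} the two forms are equal.
So the difference of $P_\phi$ and $P_{\phi'}$ vanishes on $\partial N$, and it is $0$ or $w_1$.

Finally, choose a generic section of $L$ on $N$ with no zeros on $\partial N$.
It extends without further zeros both to $M$ and to $M'$.
The two invariants are thus computed on the same surface, and Lemma \ref{lem.pin} shows that they agree.
\end{proof}

Taking $\phi'=\phi$, we see that for a transitive flow $\Arf(\phi)$ does not depend on the chosen orientation of the bundle.

\begin{proof}[Proof of Theorem \ref{thm.arf}]
Invariance follows from Lemma \ref{lem.ae} and Proposition \ref{prop.filling}.
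Let $S$ be a Birkhoff section with $\chi(\widehat S)\geq0$, let $C$ be its set of boundary orbits, and let $f$ be the return map.
Reversing time if necessary, we assume that $E^s$ is orientable.

We first determine $\widehat S$.
We have $\delta_\gamma=2\lambda_\gamma$ for each $\gamma\in C$, so every $p(c)$ is even.
By \eqref{eq.prongs}, every $p(c)$ equals $2$ and $\chi(\widehat S)=0$.
Thus the invariant foliations of $f$ on $\widehat S$ are nonsingular.
The stable one is oriented by $e_s$, so the transverse measure of the unstable one is a nonsingular closed 1-form.
Its cohomology class is a nonzero eigenvector of $f^*$, with eigenvalue of modulus different from $1$.
This is impossible on the Klein bottle, whose first Betti number is $1$.
Hence $\widehat S$ is a torus, and $f$ acts on its homology by a hyperbolic matrix.

Next we compute $q$ on $S$.
The projection of $e_s$ to $S$ has index $0$ at each collapsed boundary circle.
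Hence the boundary circles have winding number $\pm1$.
Moreover, the winding numbers of non-separating simple closed curves define a homomorphism $H_1(\widehat S;\Z)\to\Z$.
The return map preserves the direction of the vector field, so it preserves this homomorphism up to sign.
Since $f_*$ is hyperbolic, the homomorphism is zero.
By \eqref{eq.wind}, we have $q=0$ on the boundary circles of $S$, and $q(x)=q(y)=1$ for two simple closed curves $x,y\subset S\cap N(C)$ which meet once.

As $S$ is orientable, its class reduces to $w_1$ on $N(C)$.
Since $w_1$ vanishes on $T_\gamma$, the surface $S$ cuts $T_\gamma$ into an even number of annuli.
Add every second annulus to $S\cap N(C)$ and round the corners.
The result is a closed embedded surface $\Sigma\subset M$.
It is dual to $w_1$ on $N(C)$, and hence on $M$, because $H^1(M;\Z/2)$ injects into $H^1(N(C);\Z/2)$.

Let $c_1,\dots,c_m$ be the cores of the added annuli.
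They are parallel in $\Sigma$ to boundary circles of $S\cap N(C)$, so $q(c_i)=0$.
Cutting $\Sigma$ along them leaves a connected surface of genus one which contains $x$ and $y$.
So there is a symplectic basis of the form $x,y,c_1,d_1,\dots,c_m,d_m$, and
$$\Arf(\phi)=q(x)q(y)+\sum_i q(c_i)q(d_i)=1.\qedhere$$
\end{proof}

\subsection{Parity of the genus}
Let $N=N(C)$ and $\beta\in H^1(N;\Z)$.
Let $d_\gamma(\beta)\geq0$ be the divisibility of $\beta|_{T_\gamma}$, with the value $0$ for the zero class, and put
$$e(\beta)=-\frac12\sum_{\gamma\in C}\beta(\delta_\gamma).$$
The class $\beta$ is dual to a properly embedded co-oriented surface $F$ which meets $T_\gamma$ in $d_\gamma(\beta)$ parallel essential circles.
The surface $F$ need not be orientable.
We write $\widehat F$ for $F$ with its boundary circles collapsed.

\begin{lem}\label{lem.congruences}
\begin{enumerate}
\item The number $e(\beta)$ is an integer, and $e(\beta)\equiv\chi(F)\pmod2$.
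\item If $\alpha\in H^1(N;\Z)$ reduces to $w_1$, then
$\chi(\widehat F)\equiv\sum_c\alpha(c)/2\pmod2$,
where $c$ runs over the boundary circles of $F$, with any orientations.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $E=E^s\oplus E^u$, and let $n$ be the outward normal of $\partial N$.
Since the tubes are thin, we may regard $n$ as a section of $E$ and $X$ as tangent to $\partial N$, after a small homotopy.
The bundles $E|_F$ and $TF$ have the same orientation character, so $E|_F$ has an integral Euler number relative to $n$.

Because $E$ contains the line field $E^s$, this Euler number is the total rotation of $n$ relative to $E^s$ along $\partial F$.
The vector $n$ is parallel to $E^s$ exactly where $\partial F$ crosses the local stable leaves.
To find the signs, orient $F$ near a crossing, orient $M$ by $F$ and its co-orientation, and orient $E$ so that $(E,X)$ is positive.
As $n$ points towards the axis of the tube, a positive crossing of $\delta_\gamma$ with $F$ contributes $-1/2$ of a turn, and a negative one contributes $+1/2$.
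Hence the Euler number is $e(\beta)$.

Let $\nu$ be the normal field of $F$.
Modulo $2$, the obstruction to extending the 2-frame $(n,\nu)$ of $TM|_F$ from $\partial F$ to $F$ is $\chi(F)$, and the obstruction for $(n,X)$ is $e(\beta)$.
Along each boundary circle, both $\nu$ and $X$ are homotopic to fields which are constant in linear coordinates on $T_\gamma$.
So the two 2-frames are homotopic on $\partial F$, and the obstructions agree.

(2) Each $\alpha(c)$ is even, so the orientations do not matter.
We may assume that $F$ is connected.
Since $F$ is two-sided, $\alpha|_F$ reduces to $w_1(F)$.
Let $x_1,\dots,x_k$ be the cores of the crosscaps of $F$, with $k=0$ if $F$ is orientable.
With suitable orientations, $\sum_c c=2\sum_i x_i$ in $H_1(F;\Z)$.
Each $\alpha(x_i)$ is odd, so $\sum_c\alpha(c)/2\equiv k\equiv\chi(\widehat F)\pmod2$.
\end{proof}

Now let $\alpha\in H^1(N(C);\Z)$ reduce to $w_1$, and put
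\begin{equation}\label{eq.kappa}
\kappa(C,\alpha)=\frac12\Big(e(\alpha)+\sum_{\gamma\in C}d_\gamma(\alpha)\Big)\pmod2.
\end{equation}
A co-oriented surface dual to $\alpha$ is orientable, so the number in parentheses is even by Lemma \ref{lem.congruences}(1).

\begin{prop}\label{prop.kappa}
The value $\kappa(C,\alpha)$ depends on neither $C$ nor $\alpha$.
\end{prop}
\begin{proof}
Suppose that we add an orbit $\gamma$ to $C$ and restrict $\alpha$.
The integer $k=\alpha(\gamma)$ is even, and we have $\alpha(\mu_\gamma)=0$, $\alpha(\delta_\gamma)=2k$ and $d_\gamma(\alpha)=|k|$.
So \eqref{eq.kappa} changes by $(|k|-k)/2$, which is even.
It remains to compare $\alpha$ and $\alpha+2\beta$ for a fixed $C$.

The divisibility $d(A)$ of a class $A\in H^1(T^2;\Z)=\Z^2$ is odd exactly when $A\not\equiv0\pmod 2$.
Therefore
$$d(A+B)\equiv d(A)+d(B)+\det(A,B)\pmod2.$$
Apply this on $T_\gamma$ to $A_\gamma=\frac12\alpha|_{T_\gamma}$ and $B_\gamma=\beta|_{T_\gamma}$.
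If $F$ is dual to $\beta$ as above, then $\det(A_\gamma,B_\gamma)\equiv\sum_{c\subset T_\gamma}\alpha(c)/2$.
Working modulo $2$ and using both parts of Lemma \ref{lem.congruences}, we get
\begin{align*}
\kappa(C,\alpha+2\beta)-\kappa(C,\alpha)
&=e(\beta)+\sum_\gamma\big(d(A_\gamma+B_\gamma)-d(A_\gamma)\big)\\
&\equiv\chi(F)+\sum_\gamma d_\gamma(\beta)+\sum_c\frac{\alpha(c)}2\\
&=\chi(\widehat F)+\sum_c\frac{\alpha(c)}2\equiv0.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.parity}]
By Lemma \ref{lem.large} a pair $(C,\alpha)$ exists, and we put $\kappa(\phi)=\kappa(C,\alpha)$.
Formula \eqref{eq.kappa} involves only the manifold $N(C)$ and the classes $\delta_\gamma$.
So $\kappa(\phi)$ is an invariant of almost equivalence by Lemma \ref{lem.ae}.

Let $S$ be an orientable Birkhoff section of genus $g$.
Take for $C$ its set of boundary orbits and for $\alpha$ its class.
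Then $\sum_\gamma d_\gamma(\alpha)$ is the number of boundary circles of $S$, and $\sum_\gamma\alpha(\delta_\gamma)=\sum_c p(c)$.
By \eqref{eq.prongs}, we get $\kappa(\phi)\equiv\chi(\widehat S)/2=1-g\pmod 2$.
\end{proof}

\section{Anosov flows without genus one Birkhoff sections}\label{sec.examples}
It remains to realize the values of the invariants.
The flows below are of the kind introduced by Bonatti and Langevin \cite{BL} and developed by Barbot \cite{Bar} and Barbot and Fenley \cite{BF}; see \cite{BFM} for non-orientable pieces.
We give the construction in full, since we need to keep track of the bundles.

\subsection{Two blocks}
Let $B=[-1,1]\times[0,\frac12]\times\R/\Z$, with coordinates $(t,y,z)$, and put
$$r_0=\sqrt{t^2+y^2},\qquad r_1=\sqrt{t^2+(\tfrac12-y)^2}.$$
Choose smooth functions $G\geq0$ and $\rho_0>0$ on $(0,\infty)$ such that
\begin{itemize}
\item $G(r)=1/r$ near $0$, $G'<0$ on $(0,\frac13)$, and $G=0$ on $[\frac13,\infty)$, and
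\item $\rho_0(r)=r$ near $0$, and $\rho_0=1$ on $[\frac18,\infty)$.
\end{itemize}
Put $\rho=\rho_0(r_0)\rho_0(r_1)$.
For a constant $K>0$, consider the vector field
$$X=\rho\,\big(\partial_t+K(G(r_1)-G(r_0))\,\partial_z\big).$$
It preserves the density $\rho^{-1}|dt\,dy\,dz|$.
For $0<y<\frac12$, the orbit which enters at $(-1,y,z)$ leaves at $(1,y,z+A(y))$, where
$$A(y)=K\int_{-1}^1\big(G(r_1)-G(r_0)\big)\,dt.$$
The $y$-derivative of the integrand is non-negative, and it is positive at $t=0$.
Hence $A'>0$.
Near $(t,y)=(0,0)$ this derivative is $y/r_0^3$, so $A'(y)\to\infty$ as $y\to0$, and by symmetry also as $y\to\frac12$.
We fix $K$ so large that $A'\geq3$.

Take four copies $B_0,\dots,B_3$ of $B$.
We form two blocks $U$ and $V$ by gluing the halves $t\leq0$ and $t\geq0$ of their faces $y=0$ and $y=\frac12$ in the following pairs.
$$
\begin{array}{l|c|c}
 & t\leq0 & t\geq0\\ \hline
U \text{ and } V,\ y=0 & B_0B_1,\ B_2B_3 & B_1B_2,\ B_3B_0\\
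U,\ y=\frac12 & B_0B_1,\ B_2B_3 & B_1B_2,\ B_3B_0\\
V,\ y=\frac12 & B_0B_2,\ B_1B_3 & B_0B_2,\ B_1B_3
\end{array}
$$
All gluings are the identity in the coordinates, except for those in the lower right entry, which are $z\mapsto z+\frac12$.

The field $X$ and the density are smooth across the open half-faces, because near $y=0$ they depend only on $r_0$, and near $y=\frac12$ only on $r_1$.
Around the circle $t=y=0$ we use the complex coordinate $\omega$ with $\omega^2=t+(-1)^jiy$ on $B_j$.
There the flow is
$$\dot\omega=\bar\omega/2,\qquad \dot z=-K,$$
and the density is a constant multiple of the Euclidean one.
So this circle is a hyperbolic periodic orbit, and the half-faces $t<0$ and $t>0$ lie in its stable and unstable leaves respectively.
The circle $t=0$, $y=\frac12$ of $U$ has the same model with $\dot z=K$.
The two such circles of $V$ are modeled on the quotient of this by the free involution $(\omega,z)\mapsto(-\omega,z+\frac12)$.
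We call all these circles {\em edge orbits}.

The block $U$ is the product of a four-holed sphere and a circle.
It has two entrance tori $I_0\subset B_0\cup B_1$ and $I_1\subset B_2\cup B_3$ at $t=-1$, and two exit tori $O_0\subset B_3\cup B_0$ and $O_1\subset B_1\cup B_2$ at $t=1$.
On all four we use the coordinates $(x,z)\in(\R/\Z)^2$, where $x=(-1)^jy$ on $B_j$.

The block $V$ has one entrance torus, which passes through $B_0,B_1,B_3,B_2$ in this order, and one exit torus, which passes through $B_0,B_3,B_1,B_2$.
On each we choose coordinates $(x,z)\in(\R/\Z)^2$ such that, in each box, $x$ is $\pm y/2$ plus a constant and $z$ is the old coordinate plus a constant.
On the exit torus the latter constant is $\frac12$ in $B_1$ and $B_2$, and otherwise it is $0$.

\subsection{Gluing the blocks}
For signs $\sigma=(\sigma_0,\sigma_1)$ and $\tau=(\tau_0,\tau_1)$, glue $O_k$ to $I_k$ by
$$(x,z)\mapsto(\sigma_kz,-\tau_kx)\qquad(k=0,1).$$
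We denote the resulting flow by $\phi_{\sigma,\tau}$, and the image of $I_k$ by $T_k$.
Gluing the exit torus of $V$ to its entrance torus by $(x,z)\mapsto(z,x)$ gives a flow $\psi$.
The gluing maps preserve the flux of $X$, so all these flows are smooth and preserve a smooth volume.

We use the following criterion of Churchill, Franke and Selgrade \cite{CFS}.
A nonsingular chain recurrent flow on a closed manifold is Anosov if no nonzero vector of $TM/\R X$ has a bounded orbit.

\begin{prop}\label{prop.anosov}
The flows $\phi_{\sigma,\tau}$ and $\psi$ are transitive Anosov flows.
Write a vector of $TM/\R X$ on a glued torus as $\xi\partial_x+\zeta\partial_z$ in the entrance coordinates.
Then $|\zeta|>|\xi|$ on $E^s$ and $|\xi|>|\zeta|$ on $E^u$.
\end{prop}
\begin{proof}
The flows preserve a volume, so every point is non-wandering.
Let $v$ be a nonzero vector of $TM/\R X$.
The edge orbits are hyperbolic, so we may assume that $v$ lies over another orbit.
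This orbit crosses the glued tori at least once.
Let $(\xi_n,\zeta_n)$ be the image of $v$ at the $n$-th crossing.
For consecutive crossings we have
$$|\xi_{n+1}|=|\zeta_n+s_n\xi_n|,\qquad|\zeta_{n+1}|=|\xi_n|,\qquad\text{where }|s_n|\geq3.$$

Suppose that $|\xi_n|\geq|\zeta_n|$.
If there is a next crossing, then $|\xi_{n+1}|\geq2|\xi_n|=2|\zeta_{n+1}|$.
So if there are infinitely many later crossings, $v$ is unbounded in forward time.
Otherwise $\xi\neq0$ at the last crossing, where the orbit lies in the stable leaf of an edge orbit.
The relevant part of this leaf meets the torus in a circle $x=\mathrm{const}$.
So $v$ is transverse to the leaf, and again it is unbounded in forward time.

Suppose that $|\zeta_n|\geq|\xi_n|$.
If there is a previous crossing, then $|\zeta_{n-1}|\geq2|\zeta_n|=2|\xi_{n-1}|$.
If there is a first crossing, the orbit arrives there in the unstable leaf of an edge orbit, which meets the torus in a circle $z=\mathrm{const}$.
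As before, $v$ is unbounded in backward time.

By the criterion the flows are Anosov, and the same argument gives the two inequalities.
They are transitive because the non-wandering set is the whole connected manifold.
\end{proof}

\subsection{The invariants of the examples}
Let $\theta_k\in H^1(M;\Z/2)$ be the class dual to $T_k$.
Since $U$ is connected, $\theta_0$ and $\theta_1$ are independent.
They span the classes which vanish on $U$.

\begin{lem}\label{lem.w1}
For the flow $\phi_{\sigma,\tau}$ we have
$$w_1(E^u)=\sum_{\sigma_k=-1}\theta_k,\qquad w_1(E^s)=\sum_{\tau_k=-1}\theta_k.$$
\end{lem}
\begin{proof}
By Proposition \ref{prop.anosov}, an orientation of $E^u$ is given by the sign of $\xi$ on an entrance torus, and by the sign of $\zeta$ on an exit torus.
The boundary of $U$ generates $H_1(U)$, so $E^u$ is orientable on $U$.
Orient it so that $\xi>0$ on $I_0$.

The passage through $B_j$ has derivative $(\xi,\zeta)\mapsto(\xi,\zeta+(-1)^jA'\xi)$.
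For an unstable vector, the new $\zeta$ therefore has the sign of $(-1)^j\xi$.
Using $B_0$, $B_1$ and $B_2$ in turn, we find $\zeta>0$ on $O_0$, $\zeta<0$ on $O_1$, and $\xi<0$ on $I_1$.
Hence the gluing of $O_k$ to $I_k$ respects the orientation of $E^u$ exactly when $\sigma_k=1$.
This proves the first formula.

The gluing respects the orientation $dt\wedge dx\wedge dz$ of $U$ exactly when its determinant $\sigma_k\tau_k$ is $1$.
The second formula follows from $w_1(E^s)=w_1+w_1(E^u)$.
\end{proof}

\begin{ex}\label{ex.arf}
Let $\tau=(1,1)$ and $\sigma\neq(1,1)$.
Then $E^s$ is orientable, and $w_1$ is dual to the union $\Sigma$ of those $T_k$ for which $\sigma_k=-1$.
On $T_k$ the projection of $e_s$ stays in the cone $|\zeta|>|\xi|$, so it is homotopic to a constant field.
By \eqref{eq.wind}, each such torus has Arf invariant $1$.
Therefore
$$\Arf(\phi_{(-1,1),(1,1)})=1,\qquad\Arf(\phi_{(-1,-1),(1,1)})=1+1=0.$$
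Exchanging $\sigma$ and $\tau$ gives two flows with orientable unstable bundle and the same two values.

We put $\phi_0=\phi_{(-1,-1),(1,1)}$.
By Theorem \ref{thm.arf}, every Birkhoff section $S$ of $\phi_0$ satisfies $\chi(\widehat S)<0$.
\end{ex}

\begin{ex}\label{ex.kappa0}
For every $\phi_{\sigma,\tau}$ on a non-orientable manifold, $w_1$ is dual to a union of co-oriented tori.
So we may take $C=\emptyset$ in \eqref{eq.kappa}, and $\kappa(\phi_{\sigma,\tau})=0$.
In particular, every orientable Birkhoff section of $\phi_0$ has odd genus at least $3$.
For $\sigma=(-1,1)$ and $\tau=(1,-1)$, we get a flow with $\kappa=0$ for which none of $E^s$, $E^u$ and $M$ is orientable.
\end{ex}

\begin{ex}\label{ex.kappa1}
We show that $\kappa(\psi)=1$.
Let $\gamma$ be the edge orbit $t=y=0$ of $V$, and let $C=\{\gamma\}$.
Let $\ell$ be the segment from $(0,0)$ to $(-\frac12,\frac12)$ in the $(t,y)$-plane.
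The copies of $\ell\times\R/\Z$ in $B_0$ and $B_2$ meet along $y=\frac12$ and form a two-sided annulus $F$ in $N(C)$.
It cuts each of these two boxes into a left part, containing $t=-1$, and a right part.

Give the orientation $dt\wedge dy\wedge dz$ to $B_1$, to the right part of $B_0$ and to the left part of $B_2$.
Give the opposite orientation to $B_3$ and to the other two parts.
Every gluing in the table joins pieces with opposite signs, so these orientations fit together on the complement of $F$ in $V\cap N(C)$.
They change across $F$.
Hence $w_1$ is the reduction of $\alpha=[F]+\varepsilon[T]$, where $T$ is the glued torus and $\varepsilon$ is $0$ or $1$.

The curves $\delta_\gamma$ are $z$-circles disjoint from $F$, so $\alpha(\delta_\gamma)=0$.
A meridian of $\gamma$ runs through $B_0,B_1,B_2,B_3$ in this order, and it crosses $F$ from right to left in both $B_0$ and $B_2$.
So $\alpha(\mu_\gamma)=\pm2$.
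In particular the manifold is non-orientable.
We get $e(\alpha)=0$ and $d_\gamma(\alpha)=2$, and thus $\kappa(\psi)=1$.

Both $E^s$ and $E^u$ are reversed along the edge orbits in $y=\frac12$.
So for $\psi$, too, none of $E^s$, $E^u$ and $M$ is orientable.
\end{ex}

\begin{proof}[Proof of Corollary \ref{cor.eight}]
The type is an invariant by Lemma \ref{lem.ae}.
Example \ref{ex.arf} gives two classes in each of the two types with exactly one orientable bundle.
Examples \ref{ex.kappa0} and \ref{ex.kappa1} give two classes in the remaining type on non-orientable manifolds.
By Lemma \ref{lem.w1}, the two types on orientable manifolds are realized by $\sigma=\tau=(1,1)$ and $\sigma=\tau=(-1,1)$.
\end{proof}

\subsection{Hyperbolic manifolds}
To finish, we apply Goodman's surgery to $\phi_0$.
Fenley \cite[Theorem 8.1]{Fen} used the same operation to obtain Anosov flows on non-orientable hyperbolic manifolds.

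\begin{thm}[\cite{Goo}]\label{thm.goodman}
Let $\gamma$ be a periodic orbit of an Anosov flow along which $E^s$ and $E^u$ are orientable, and let $n\in\Z$.
On the boundary of an arbitrarily thin tube around $\gamma$ there is an annulus, transverse to the flow and with core $\lambda_\gamma$, with the following property.
Cutting along the annulus and regluing by a power of a Dehn twist gives an Anosov flow on the manifold obtained by Dehn surgery on $\gamma$ with slope $\mu_\gamma+n\lambda_\gamma$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm.main}]
By Lemma \ref{lem.large} and Theorem \ref{thm.fried}, the flow $\phi_0$ has a large set $C$ which contains the boundary orbits of a Birkhoff section.
The interior of $N(C)$ is the mapping torus of a pseudo-Anosov map of a punctured surface, so it is hyperbolic \cite{Th2}.
Its cusps are tori.
Let $M_n$ be the filling of $N(C)$ along the slopes $\mu_\gamma+n\lambda_\gamma$, $\gamma\in C$.
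By the hyperbolic Dehn surgery theorem \cite{Th1}, $M_n$ is hyperbolic for large $n$, and the lengths of the core geodesics tend to $0$.
Hence infinitely many of the $M_n$ are distinct.

Apply Theorem \ref{thm.goodman} to each $\gamma\in C$ in turn, inside the tubes which were removed to form $N(C)$.
We obtain an Anosov flow $\phi_n$ on $M_n$.
A non-transitive Anosov flow on an orientable manifold has an incompressible transverse torus \cite{Bru}.
So for large $n$ the lift of $\phi_n$ to the orientation cover is transitive, and so is $\phi_n$.

The surgery does not change the flow in a smaller neighborhood of $\gamma$.
Thus $\gamma$ is still a periodic orbit of $\phi_n$, with the same stable framing.
It can be pushed out to the curve $\lambda_\gamma$ on $T_\gamma$ without meeting the surgery annulus.
Hence Proposition \ref{prop.filling} applies.
It shows that $\phi_n$ has an orientable stable or unstable bundle, and that $\Arf(\phi_n)=\Arf(\phi_0)=0$.
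By Theorem \ref{thm.arf}, every Birkhoff section $S$ of $\phi_n$ satisfies $\chi(\widehat S)<0$.

Finally, a suspension which is almost equivalent to $\phi_n$ has the same type, and so it has an Arf invariant.
Its fiber is a Birkhoff section of Euler characteristic $0$, so this invariant is $1$.
This contradicts Theorem \ref{thm.arf}.
\end{proof}

\begin{rmk}
The lift of $\phi_0$ to the orientation cover is a transitive flow with orientable bundles on a graph manifold.
By Tsang \cite{Ts1,Ts2}, it has a genus one Birkhoff section.
So the existence of such a section does not pass to the quotient by a free involution.
\end{rmk}

\begin{rmk}
We have not shown that the invariants are complete.
In particular, it remains open whether $\Arf(\phi)=1$ implies the existence of a genus one Birkhoff section, and whether the number of classes in Corollary \ref{cor.eight} is exactly eight.
\end{rmk}

\end{document}
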